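# Tacit Collusion with Flexible Production: Randomize Output to Keep the Score Secret

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a Cournot duopoly in which firms observe only a price with Brownian noise and can adjust output very frequently. Sannikov and Skrzypacz (2007) showed that collusion is impossible in this environment, and Rahman (2014a) restored it through mediated communication. We show that, under linear demand, no communication is needed. With private strategies and public randomization, patient firms attain almost the monopoly profit in exact equilibrium, however short the period. Each firm adds a small secret perturbation to its output. This lets it keep a score that responds to its rival's output but that the rival cannot infer from prices.

## 1 Introduction

Firms that cannot see each other's output must police a cartel through the market price. When they can react to every small price movement, this becomes very costly. A low price does not identify who overproduced, so both firms must be punished, and punishments based on little evidence are mostly mistakes. Sannikov and Skrzypacz (2007) show that, as the period length vanishes, these mistakes consume all gains from collusion at every discount rate.

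Their theorem concerns strategies that depend only on public information. Rahman (2014a) shows that firms can collude if a mediator sends them secret recommendations and releases information infrequently. This leaves open whether *tacit* collusion is possible. The distinction matters because competition law targets communication. If the impossibility extended to all equilibria without communication, a ban on communication would suffice to keep such markets competitive.

This paper shows that it does not extend. We consider two firms with linear demand and perfectly divisible output. There is no mediator, and there are no messages or transfers. The firms observe prices and a public randomization device.

Section 3 confirms that the device alone does not help: pure-strategy equilibria yield at most the Cournot profit in the limit (Proposition 1). Section 4 contains the main result, Proposition 2. It implies that every payoff pair strictly above the Cournot payoffs and strictly below the monopoly frontier is an equilibrium payoff for patient firms (Corollary 1). The required patience does not depend on the period length.

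The construction has two parts. First, each firm perturbs its output by a small, nearly Gaussian amount and holds it fixed for a long time. When it evaluates its rival, it deliberately *overcorrects* the price for its own perturbation. The resulting estimate of the rival's output is nearly unbiased, and its error is nearly independent of what the rival sees. The evidence relevant for punishment therefore reaches the rival with a delay, although prices are public at once.

Second, a firm with strictly concave profit must be exactly willing to randomize. We remove the remaining incentive errors through a rare audit, in which a firm signals its past output through its current output. The audit requires randomization too, so its rounds are themselves audited. We show that this regress can continue indefinitely with bounded stakes.

### 1.1 Related literature

The model descends from Green and Porter (1984). The price fails the pairwise identifiability condition of Fudenberg, Levine, and Maskin (1994), as does output in the partnership of Radner, Myerson, and Maskin (1986). Sannikov and Skrzypacz (2010) study public equilibria of general games with frequent actions. Sugaya and Wolitzky (2025) show that withholding feedback has little value when pairwise identification holds. Here it fails, and the value is the entire gain from collusion.

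The benefit of delaying information is due to Abreu, Milgrom, and Pearce (1991). Compte (1998) and Kandori and Matsushima (1998) obtain delay through infrequent communication of private signals, and Matsushima (2004) through conditionally independent signals. Fong, Gossner, Hörner, and Sannikov (2011) design scores about which the opponent's signals reveal little. Kandori and Obara (2006) show that private strategies can outperform public ones under public monitoring.

Closest to this paper are Rahman (2014a, 2014b). There, secret random actions generate latent scores that sustain cooperation with frequent actions. That idea is his. Our contribution is to dispense with the mediator and with all messages.

We also borrow from the belief-free literature. Each firm controls its rival's payoff through a good and a bad state, as in Piccione (2002), Ely and Välimäki (2002), and Hörner and Olszewski (2006). Reporting through actions to make incentives exact appears in Hörner and Olszewski (2006) and Sugaya (2022). Our tests of reports are related to the lotteries of Crémer and McLean (1988). Those repeated-game constructions use finite action sets and a monitoring structure that is held fixed as players become patient. With finitely many outputs, a reward linear in the price can make two adjacent outputs equally good. With divisible output, any such reward leaves profit strictly concave, so randomization needs a different source of incentives.

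## 2 Model

**Environment.** Two firms act in periods $n=1,2,\dots$ of length $\Delta$. Firm $i$ chooses $q_{in}\in[0,\bar q]$, where capacity $\bar q$ exceeds the monopoly output $1/2$. The price, net of marginal cost, is
$$p_n=1-q_{1n}-q_{2n}+\sigma\varepsilon_n/\sqrt\Delta ,$$
where $\sigma>0$ and the $\varepsilon_n$ are independent standard normal variables.

**Information.** A firm observes its own outputs, all past prices, and an independent public uniform draw before each period. Prices and draws form the *public history*. Each firm may also randomize privately.

**Payoffs.** With $\delta=e^{-r\Delta}$ and $r>0$, firm $i$ receives $(1-\delta)\mathbb E\sum_n\delta^{n-1}q_{in}p_n$. The Cournot payoff is $1/9$ per firm, and the monopoly profit is $1/4$.

**Equilibrium.** Prices have full support, so Bayes' rule determines beliefs. An *equilibrium* is a Nash equilibrium in which each firm's continuation is optimal after almost every public history, whatever its own past outputs.

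### 2.1 A normalized game

Set $x_i=2q_i/\bar q-1$. After an affine transformation of the price and a change of the time unit, neither of which affects $\delta$, actions lie in $[-1,1]$ and the signal is
$$u_n\sim N\big((x_{1n}+x_{2n})\Delta,\ \Delta\big). \tag{1}$$
The expected flow payoff from action $x$ against action $\theta$ has the form
$$g_i(x,\theta)=-\gamma x^2+(\alpha_0+\alpha_1\theta)x+\alpha_2+\alpha_3\theta,\qquad \gamma>0. \tag{2}$$
We treat all games of the form (1)–(2). The coefficients may differ across players. Throughout, $j$ denotes the rival of $i$.

## 3 Pure strategies

We begin with the impossibility result of Sannikov and Skrzypacz (2007). Appendix A.1 gives a short proof for our setting, which includes public randomization.

**Proposition 1.** *Let $\bar q\ge2/3$ and fix $r$. As $\Delta\to0$, the supremum of total profit over pure-strategy Nash equilibria converges to the Cournot level $2/9$.*

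Under pure strategies, each firm always knows how close it is to being punished. Transfers of continuation value cannot restrain total output, since strengthening one firm's incentive weakens the other's. Value must therefore be destroyed, and in the best equilibrium this must be done on the evidence of a single period.

## 4 Randomize output to keep the score secret

### 4.1 Collusion without communication

**Proposition 2.** *Consider a game of the form (1)–(2). Suppose that actions $\mu_i^G,\mu_i^B\in(-1,1)$ and numbers $v_i^G,v_i^B$ satisfy, for $i=1,2$,*
$$\sup_{x\in\mathbb R}g_i(x,\mu_j^B)<v_i^B<v_i^G<\min_{s\in\{G,B\}}g_i(\mu_i^s,\mu_j^G). \tag{3}$$
*Then there are $\bar r,\bar\Delta>0$ such that, for all $r<\bar r$ and all $\Delta<\bar\Delta$, every point of $[v_1^B,v_1^G]\times[v_2^B,v_2^G]$ is an equilibrium payoff.*

In the duopoly, let the $G$-outputs be positive with $q_1^G+q_2^G=1/2$, and let both $B$-outputs be $1/2$. Against $q_j^G$, both $q_i^G$ and $1/2$ earn $q_i^G/2$. Against $1/2$, no output earns more than $1/16$. Hence:

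**Corollary 1.** *Let $v_1,v_2>1/16$ and $v_1+v_2<1/4$. There are $\bar r,\bar\Delta>0$ such that $(v_1,v_2)$ is an equilibrium payoff of the duopoly for all $r<\bar r$ and all $\Delta<\bar\Delta$.*

In particular, we may fix $r$ and let $\Delta\to0$, which is the limit taken in Proposition 1.

### 4.2 A secret score

For intuition, ignore discounting and all bounds. Suppose $j$ draws $\theta\sim N(\mu,1/P_0)$ and plays it for a length of time $t$. Let $Y=\sum u_n$, and let $A=\Delta\sum x_n$ be the cumulative action of $i$. With $P=P_0+t$, firm $j$ computes
$$X=Y-\mu t-P(\theta-\mu). \tag{4}$$
The natural estimate of $A$ would use the coefficient $t$ in place of $P$. With the larger coefficient, $X$ is distributed as $N(A,P)$ *conditional on everything $i$ knows*. Prices tell firm $i$ nothing about whether it has been lucky.

Now reward $i$ with $t\,[v-g_i(X/t,\theta)]-\gamma P/t-\alpha_1$. Its expected profit plus reward is
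$$tv-\gamma\,\mathbb E\Big[\Delta\sum_n(x_n-A/t)^2\Big].$$
All constant action paths are optimal, so $i$ is willing to randomize in the same way as $j$.

This calculation is not a proof, because actions and rewards must be bounded. Truncating them creates small errors, and any error destroys indifference. The audit corrects these errors exactly.

### 4.3 Equilibrium strategies

By (3), continuity, and concavity, there are $\eta,\rho>0$ such that each interval $[\mu_i^s-\rho,\mu_i^s+\rho]$ lies in $[-1,1]$ and:

- $g_i(x,\theta)\le v_i^B-\eta$ for all $x\in\mathbb R$ if $|\theta-\mu_j^B|\le\rho$;
- $g_i(x,\theta)\ge v_i^G+\eta$ if $|\theta-\mu_j^G|\le\rho$ and $x$ is within $2\rho$ of the segment between $\mu_i^G$ and $\mu_i^B$.

Let $\kappa=14/\rho$, let $T$ be a large integer, and let $\lambda=e^{-\sqrt T}$. Define the grid $\mathcal M=T^{-1}\mathbb Z\cap[-1,1]$. Let $\mathcal M_i^s$ be the set of grid points within $\rho$ of $\mu_i^s$, and let $\mathcal M_i=\mathcal M_i^G\cup\mathcal M_i^B$.

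Assign to each grid point a codeword in $\{-1,1\}^J$, where $J=O(\log T)$ is odd, so that distinct codewords differ in at least three places. Repeating each binary digit three times achieves this.

Play is divided into *phases*. Each firm starts a phase in a private state $G$ or $B$.

**Production.** Firm $j$ in state $s$ draws a *level* $\theta\in\mathcal M_j^s$ with probability proportional to $\exp(-\kappa T(\theta-\mu_j^s)^2/2)$ and plays it in every period. After each period, a public *alarm* rings with probability $\lambda\Delta$. Production ends as soon as the alarm rings, the cumulative signal $Y$ satisfies $|Y|\ge4T$, or the elapsed time reaches $T$. A public lottery then starts an audit with probability $\lambda$. Otherwise the phase ends.

**Audit.** An audit consists of rounds, and each round consists of $J$ *slots*. In a slot, each firm plays a constant *sign*, $-1$ or $1$. The slot ends once its cumulative signal $U$ satisfies $|U|\ge1/4$ or its duration reaches $1$.

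In each round, a fair public coin selects a *speaker*. The other firm chooses each of its signs by a fresh fair coin. The speaker has a word to send:

- In round 1, it is the codeword of its level.
- In round $k\ge2$, a public lottery names one slot of round $k-1$ uniformly. The word is the speaker's sign in that slot, repeated $J$ times.

The speaker follows its word with two exceptions. It uses a fresh fair coin in one slot, which it selects privately and uniformly. It also uses fresh fair coins for the rest of the round if a slot ends with $|U|>1$. After each round, a fair public coin either ends the phase or starts another round.

The private slot keeps the speaker unpredictable, which is needed to discipline the listener. The redundancy of the code keeps the message intact.

**Scores.** Call a pure strategy of $i$ in a phase *obedient* if it follows these rules for some level in $\mathcal M_i$ and some realization of its private draws. Let $N$ be the number of periods in the phase.

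**Proposition 3.** *Assume (3) and let $T$ be large. There are $M,\bar r,\bar\Delta>0$ such that the following holds for $r<\bar r$ and $\Delta<\bar\Delta$. For each $i$ and each state $s$ of $j$, there is a score $\Psi$, determined by $j$'s information at the end of the phase, such that*

- *$\Psi\in[-M,0]$ if $s=G$, and $\Psi\in[0,M]$ if $s=B$;*
- *every strategy of $i$ satisfies*
$$\mathbb E\Big[\sum_{n=1}^N\delta^{n-1}\Delta\big(g_i(x_{in},x_{jn})-v_i^s\big)+\delta^N\Psi\Big]\le0, \tag{5}$$
*with equality for every obedient strategy.*

Firm $j$ delivers the score by switching its state with probability proportional to $|\Psi|$. Because $M$ depends on neither $r$ nor $\Delta$, a single patience threshold works for all short periods. This yields Proposition 2.

## 5 Discussion

### 5.1 Partnerships

Suppose two partners choose efforts $e_i\in[0,\bar e]$, with $\bar e>1$, at cost $e_i^2/2$. They equally share an output flow of $e_1+e_2$ plus Brownian noise. The static equilibrium gives each $3/8$, and the first best gives each $1/2$. With efforts $1$ in state $G$ and $1/2$ in state $B$, the outer terms of (3) are $3/8$ and $1/2$. Patient partners can thus approach the first best, uniformly in the period length.

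### 5.2 Scope

The proof uses two players, a signal that is additive in actions, a capacity constraint, and public randomization. We do not cover nonlinear demand or larger cartels. The linear case suffices to show that the impossibility theorem does not extend to private strategies. The patience our construction requires is extreme, and we have not tried to optimize it.

### 5.3 Concluding remarks

Fast public information undermines collusion when it tells each firm where it stands. Firms can prevent this on their own, because a small private perturbation of output changes how a public price is read. Flexible production and a ban on communication therefore do not, by themselves, rule out collusive equilibria.

## A Proofs

### A.1 Proof of Proposition 1

Pure strategies can be taken to depend only on the public history. By full support, almost every continuation of a Nash equilibrium is then a Nash equilibrium.

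Let $\bar W\ge2/9$ be the supremum in the statement. Choose an equilibrium and a first public draw with total payoff at least $\bar W-(1-\delta)\Delta$. Let $Q$ be total first-period output. Let $b(p)\ge0$ be the shortfall of total continuation value from $\bar W$; it is bounded uniformly in $\Delta$. Then
$$\delta\,\mathbb Eb\le(1-\delta)\big(Q(1-Q)-\bar W+\Delta\big).$$
Thus $\mathbb Eb=O(\Delta)$ and $\bar W\le Q(1-Q)+\Delta$.

If $Q<2/3$, both firms can raise output. Adding their first-order conditions and applying Hölder's inequality gives
$$(1-\delta)(2-3Q)\le\frac{\sqrt\Delta}{\sigma}\mathbb E\big[b\,|\varepsilon_1|\big]=O\big(\sqrt\Delta\,(\mathbb Eb)^{3/4}\big)=O(\Delta^{5/4}).$$
In all cases, therefore, $Q\ge2/3-O(\Delta^{1/4})$. Hence $\bar W\le2/9+O(\Delta^{1/4})$. ∎

### A.2 Proof of Proposition 2

We use Proposition 3, which is proved below. At the end of each phase, let $j$ switch its state with probability
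$$\frac{(1-\delta)|\Psi|}{\Delta(v_i^G-v_i^B)}\le\frac{rM}{v_i^G-v_i^B}.$$
This is at most one for small $r$. If $s'$ denotes $j$'s next state, (5) becomes
$$\mathbb E\Big[(1-\delta)\sum_{n=1}^N\delta^{n-1}g_i(x_{in},x_{jn})+\delta^Nv_i^{s'}\Big]\le v_i^s,$$
with equality under obedience.

Iterate over phases. Firm $i$ obtains at most $v_i^s$, even if it is told $j$'s state at the start of each phase. It obtains exactly $v_i^s$ if it is always obedient, whatever its own states are. So the profile is a Nash equilibrium. Independent lotteries over the initial states give every point of the rectangle.

It remains to specify play after a firm's own deviations. Given a public history, the rival has finitely many possible private histories. The firm thus faces a discounted dynamic program with compact actions, whose payoffs and transition densities are continuous in its past and current actions. Value iteration and the measurable maximum theorem give a measurable policy that is optimal at every history. Let the firm adopt it after its first deviation. This changes neither the outcome nor the rival's problem. At the remaining histories, optimality holds almost everywhere by the Nash property and full support. ∎

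### A.3 Proof of Proposition 3

We prove three lemmas and then assemble the score.

Fix $i$ and $s$. Write $g=g_i$, $v=v_i^s$, $\mu=\mu_j^s$, $x_n=x_{in}$, and
$$G_n=\Delta\big(g(x_n,x_{jn})-v\big).$$
Let $\xi=-1$ if $s=G$ and $\xi=1$ if $s=B$. It suffices to consider pure strategies of $i$, so $x_n$ is a function of the public history.

Positive constants $c,C$ may change from line to line. They do not depend on $T$, $r$, $\Delta$, or the strategy. We write $\mathrm{poly}$ for a bound of the form $T^C$. Note that $C^J\le\mathrm{poly}$ and $\lambda\cdot\mathrm{poly}\to0$ as $T\to\infty$. We first take $T$ large, then take $r$ so small that
$$r\le\lambda,\qquad e^{r(T+1+4J)}\le2, \tag{6}$$
and take $\Delta$ small, independently of $r$.

Let $\theta$ be $j$'s level and $n_1$ the number of production periods. Say that production *overshoots* if it ends with $|Y|>4T+1$. For a constant $c_0\in[-1,1]$ to be chosen later, define
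$$\Phi=c_0+\sum_{n\le n_1}G_n,\qquad D=\Delta\sum_{n\le n_1}\operatorname{dist}(x_n,\mathcal M)^2 .$$

The first lemma removes discounting and overshooting from the production stage.

**Lemma 1.** *There is a function $\Omega\in[0,3]$ of the public production history, equal to zero after an overshoot, such that every strategy satisfies*
$$\Big|c_0+\mathbb E\sum_{n\le n_1}\delta^{n-1}G_n-\mathbb E[\Omega\Phi]\Big|\le\lambda\,\mathbb E[\Omega D].$$

*Proof.* In this proof $T$ is fixed and $\Delta\to0$. Asymptotic bounds may depend on $T$ and are uniform in $r\le\lambda$.

Suppose production ends in period $n$. If the alarm did not ring, set $\Omega=\delta^n\mathbf 1\{\text{no overshoot}\}$. If it rang, set $\Omega=\delta^{n-1}\omega(u_n)$. The function $\omega$ is chosen below. It vanishes for $|u|>1$ and may depend on the previous cumulative signal $y\in(-4T,4T)$.

For $z\in[-2,2]$, let $\mathbb E_z$ refer to $u\sim N(z\Delta,\Delta)$, and define
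$$e(z)=\lambda\Delta\,\mathbb E_z\omega(u)+(1-\lambda\Delta)\,\delta\,\mathbb P_z\big(|y+u|\le4T+1\big)-1 .$$
We choose $\omega$ so that $e$ and $e'$ vanish at the $4T+1$ nodes $T^{-1}\mathbb Z\cap[-2,2]$.

Let $\omega_0=(1-(1-\lambda\Delta)\delta)/(\lambda\Delta)\in[1,2]$. For $\omega=\omega_0\mathbf 1\{|u|\le1\}$, Gaussian tail bounds give $\|e\|_{C^2}=O(e^{-1/(4\Delta)})$, uniformly in $y$.

To remove this error at the nodes, take a polynomial $p$ of degree at most $8T+1$. Obtain $\hat p(u)$ by replacing each $z^k$ with $\Delta^{-k/2}\mathrm{He}_k(u/\sqrt\Delta)$, where $\mathrm{He}_k$ is the probabilists' Hermite polynomial. Then $\mathbb E_z\hat p=p(z)$. Restricting $\hat p$ to $|u|\le1$ changes this mean by $O(e^{-1/(4\Delta)})\|p\|$ in $C^2$.

Consider the linear map from $p$ to the values and derivatives of $\mathbb E_z[\hat p\,\mathbf 1\{|u|\le1\}]$ at the nodes. It converges to the isomorphism of Hermite interpolation, so its inverse is bounded for small $\Delta$. Hence there is $p$ with $\|p\|=O(\Delta^{-1}e^{-1/(4\Delta)})$ such that
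$$\omega=(\omega_0+\hat p)\,\mathbf 1\{|u|\le1\}$$
makes $e$ and $e'$ vanish at all nodes. On $|u|\le1$ we have $|\hat p|=O(\Delta^{-8T-1})\|p\|\to0$, so $\omega\in[0,3]$. Also $\|e''\|_\infty=o(\Delta)$. Since $\theta\in\mathcal M$,
$$|e(x+\theta)|\le\epsilon\,\Delta\operatorname{dist}(x,\mathcal M)^2,\qquad\text{where }\epsilon\to0 .$$

Consider the process that equals $\delta^n$ while production continues after period $n$, and equals $\Omega$ once production has ended. Its expected increment in production period $n$ is $\delta^{n-1}e(x_n+\theta)$. Let $\mathcal F_n$ consist of $\theta$ and the history before period $n$. On $\{n_1\ge n\}$,
$$\big|\mathbb E[\Omega\mid\mathcal F_n]-\delta^{n-1}\big|\le\epsilon\,\mathbb E[D\mid\mathcal F_n]. \tag{7}$$
Multiply by $|G_n|\le C\Delta$, which is $\mathcal F_n$-measurable, and sum over $n$. Treating $c_0$ with $n=1$, we find that the left-hand side in the lemma is at most $CT\epsilon\,\mathbb ED$.

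By (6), (7), and $D\le T+1$, we also have $\mathbb E[\Omega\mid\mathcal F_n]\ge1/4$ on $\{n_1\ge n\}$. Hence $\mathbb E[\Omega D]\ge\mathbb ED/4$, and the claim follows for small $\Delta$. ∎

Next we define the *stake* $H$. If production ends before period $\lceil T/\Delta\rceil$, let $j$ privately simulate the remaining alarm draws up to that period. Set $H=1+1/\lambda$ if some actual or simulated alarm rings, or if $|\theta-\mu|\ge1/(2\kappa)$. Otherwise set $H=1$. The law of $H$ does not depend on $i$'s strategy, and
$$\mathbb EH\le1+\lambda^{-1}\big(\lambda(T+1)+e^{-cT}\big)\le T+3. \tag{8}$$

The second lemma provides a main score $F$ and a correction $R_m$ for each level $m$ that $i$ might report.

**Lemma 2.** *At every terminal public production history $h$ without overshoot, there are functions $F(\theta)$ and $R_m(\theta)$, $m\in\mathcal M_i$, with $0\le\xi F\le\mathrm{poly}$ and $|R_m|\le\mathrm{poly}\cdot\lambda H$, such that every strategy satisfies*
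$$\mathbb E[\Phi+F+R_m\mid h]\le-\lambda D .$$
*The left-hand side is zero if $i$ played $m$ throughout. The bounds are uniform in $c_0\in[-1,1]$.*

*Proof.* Let $t=n_1\Delta\le T+1$ and $A=\Delta\sum_{n\le n_1}x_n\in[-t,t]$. By (1), the posterior of $\theta$ on $\mathcal M_j^s$ is proportional to $\exp(-P(\theta-\bar\theta)^2/2)$, where
$$P=\kappa T+t,\qquad \bar\theta=\mu+\frac{Y-A-\mu t}{P}.$$
Write $\mathbb E_A$ for this posterior expectation. Since $|Y-A-\mu t|\le7T$, we have $|\bar\theta-\mu|\le\rho/2$. We distinguish three cases.

- (a) $t\ge T$.
- (b) $t<T$ and the alarm rang.
- (c) $t<T$ and the alarm did not ring, so $|Y|\ge4T$.

In cases (a) and (b), let $I=\mathcal M_j^s$. In case (c), let $I=\{\theta\in\mathcal M_j^s:|\theta-\mu|\ge1/(2\kappa)\}$, and note that $|\bar\theta-\mu|\ge2T/P\ge1/\kappa$. In every case, and for every $A\in[-t,t]$, the set $I$ contains all grid points within $1/(2\kappa)$ of $\bar\theta$.

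*Step 1: Gaussian approximation.* Let $p(\theta)$ be a polynomial of degree at most two, with coefficients bounded by $\mathrm{poly}$. We claim that, as functions of $A\in[-t,t]$, both $\mathbb E_A[p\mathbf 1_I]$ and $\mathbb E_Ap$ are within $e^{-cT}$ in $C^2$ of the mean of $p$ under $N(\bar\theta,1/P)$.

Let $\varphi$ be the density of this normal law, and let $k\le4$. By Poisson summation, $T^{-1}\sum_{\theta\in\mathbb Z/T}\theta^k\varphi(\theta)$ differs from $\int\theta^k\varphi$ by at most
$$C\sum_{l\ne0}|l|^4e^{-2\pi^2l^2T^2/P}\le e^{-cT}.$$
Points farther than $1/(2\kappa)$ from $\bar\theta$ contribute at most $e^{-cT}$. So the moments of order at most four agree up to $e^{-cT}$, with or without $\mathbf 1_I$. Both families of laws are exponential tilts by $e^{-\theta A}$, so both satisfy
$$\partial_A\mathbb E_Af=-\mathbb E_A[f\,(\theta-\mathbb E_A\theta)],\qquad \partial_A^2\mathbb E_Af=\mathbb E_A\big[f\,\big((\theta-\mathbb E_A\theta)^2-\operatorname{Var}_A\theta\big)\big]. \tag{9}$$
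The claim follows.

*Step 2: tests of a report.* Fix $m$ and let $z=A-mt$. The statistic $X$ in (4) equals $A+P(\bar\theta-\theta)$. Under the normal law, the polynomials
$$p_0=1,\qquad p_1=X-mt,\qquad p_2=(X-mt)^2-P$$
therefore have means $1$, $z$, and $z^2$. By Step 1, we can add to each $p_k\mathbf 1_I$ a combination of $p_0\mathbf 1_I$ and $p_1\mathbf 1_I$, with coefficients at most $e^{-cT}$, so that its mean matches $z^k$ exactly in value and slope at $z=0$. This gives functions $\psi_k(\theta)$, supported on $I$, with
$$|\psi_k|\le\mathrm{poly},\qquad|\mathbb E_A\psi_k-z^k|\le e^{-cT}z^2\qquad(k=0,1,2). \tag{10}$$

*Step 3: the main score.* By (2),
$$\mathbb E[\Phi\mid h]=\phi(A)-\gamma\Delta\sum_n(x_n-A/t)^2,\qquad\phi(A)=c_0+t\big(g(A/t,\mathbb E_A\theta)-v\big).$$
We choose $F$ so that $f(A)=\phi(A)+\mathbb E_AF$ satisfies, for every $m\in\mathcal M_i$ and $A\in[-t,t]$,
$$|f(mt)|,\,|f'(mt)|\le\beta,\qquad f(A)\le f(mt)+f'(mt)z+\beta z^2-\lambda z^2/t. \tag{11}$$
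Here $\beta=2\lambda$ in case (a), and $\beta=CT$ in cases (b) and (c).

In cases (b) and (c), take $F=0$. By (9), $\phi(A)+\gamma A^2/t$ has $C^2$ norm at most $CT$. Since $\lambda\le\gamma$, (11) holds.

In case (a), define
$$F^\circ=t\big(v-g(X/t,\theta)\big)-\gamma P/t-\alpha_1-c_0 .$$
Under the normal law, $X^2$ has mean $A^2+P$ and $\theta X$ has mean $\bar\theta A-1$. Step 1 then gives $\|\phi+\mathbb E_AF^\circ\|_{C^2}\le e^{-cT}$.

If $s=B$, then $F^\circ\ge\eta t-C\ge0$, and we take $F=F^\circ$.

If $s=G$, take $F=\min\{F^\circ,0\}$ and let $f_+(A)=\mathbb E_A\max\{F^\circ,0\}$. By the choice of $\rho$, $F^\circ>0$ requires $|X/t-m|>\rho$. For $|z|\le1$ this requires $|\theta-\bar\theta|\ge c$, which has posterior probability at most $e^{-cT}$. By (9), $f_+$ has $C^2$ norm at most $e^{-cT}$ on $|z|\le1$. Using Taylor's theorem there, and $f_+\ge0$ for $|z|>1$, we obtain
$$-f_+(A)\le-f_+(mt)-f_+'(mt)z+2e^{-cT}z^2 .$$

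In both states, $f(mt)$ and $f'(mt)$ are thus at most $e^{-cT}$ in absolute value, and $f$ exceeds its tangent at $mt$ by at most $e^{-cT}z^2$. Since $e^{-cT}\le\lambda$ and $t\ge1$, (11) holds.

*Step 4: the correction.* Set
$$R_m=-f(mt)\psi_0-f'(mt)\psi_1-2\beta\psi_2 .$$
By (10) and (11), $f(A)+\mathbb E_AR_m\le-\lambda z^2/t$, with equality at $z=0$. The inequality in the lemma follows from $\lambda\le\gamma$ and
$$\Delta\sum_n(x_n-A/t)^2+z^2/t=\Delta\sum_n(x_n-m)^2\ge D .$$
Finally, $|R_m|\le\mathrm{poly}\cdot\lambda$ in case (a). In cases (b) and (c), $|R_m|\le\mathrm{poly}$, and $\lambda H\ge1$ wherever $R_m\ne0$. ∎

We turn to the audit. Consider one slot, condition on the history at its start, and number its periods from one. Let $b$ be $j$'s sign, $\tau\le2$ the duration of the slot, and $U$ its final cumulative signal. Define
$$S=\Delta\sum_nx_n,\qquad d=\tau-|S|,\qquad K=\mathbf 1\{|U|\le1\}.$$
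Then $d\ge\Delta\sum_n(1-|x_n|)$, and $d=0$ exactly when $i$ plays a constant sign.

The third lemma shows that $j$ can read $i$'s sign in conditional expectation, using bounded statistics.

**Lemma 3.** *For small $\Delta$, there are statistics with the following properties under every strategy of $i$. In (a) and (b), $b$ is a fresh fair coin and $a\in\{-1,1\}$. Parts (c) and (d) hold conditional on either value of $b$.*

*(a) There are functions $\chi_a$ of $b$ and the slot's signals, with $|\chi_a|\le CK/\tau$, whose means $w_a$ given those signals satisfy $w_1+w_{-1}=K$ and*
$$cK(\tau+aS)\le\tau w_a\le CK(\tau+aS).$$

*(b) There are functions $L_a$ of the slot's signals with $0\le L_a\le C\tau K$ and*
$$\Big|\mathbb E\sum_aw_aL_a-1\Big|\le C\,\mathbb Ed .$$

*(c) There is a function $\hat G$ of $b$ and the slot's signals with $|\hat G|\le C$ and*
$$\Big|\mathbb E\Big[\sum_n\delta^{n-1}G_n-\hat G\Big]\Big|\le C\,\mathbb Ed .$$

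*(d) We have $\mathbb E[\tau K]\ge c$. At any point while the slot is running, the conditional probability that $K=1$ is at least $1/2$.*

*Proof.* (a) The posterior mean of $b$ is $\tanh(U-S)$. Set
$$\chi_a=K\,\frac{b-\tanh(U+a\tau)}{\tanh(U-a\tau)-\tanh(U+a\tau)} .$$
The claims follow because $|S|\le\tau$ and the derivative of $\tanh$ lies between two positive constants on $[-3,3]$.

(b) We construct a nonnegative martingale whose terminal value is of order $\tau$. Let $U_n$ and $S_n$ denote partial sums. Let $f(y)=(1/16-y^2)^+$, and let $\bar f(y)$ be the mean of $f(y+u)$ for $u\sim N(0,\Delta)$. Define the public process
$$\ell_0=1/16,\qquad\ell_n=\frac{(\ell_{n-1}-\Delta)^+}{\bar f(U_{n-1})}\,f(U_n).$$
Since $\bar f\ge f-\Delta$ and $\bar f>0$, induction shows that the fraction is at most one and that $\ell_n\le f(U_n)$.

For an action path $x$, predict $u_n$ by the mixture of the laws $N((x_n+b)\Delta,\Delta)$ in which $b$ has mean $\tanh(U_{n-1}-S_{n-1})$. Under this prediction, let $\zeta_n[x]$ be the mean of $\ell_{n-1}-\ell_n$, and let $p_n[x]$ be the probability that $|U_n|\le1$.

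The function $f$ is $1/2$-Lipschitz and $|x_n+b|\le2$. So the mean of $\ell_n$ is within $\Delta$ of $\ell_{n-1}-\Delta$ when $\ell_{n-1}>\Delta$, and $\ell_n=0$ otherwise. Hence $0\le\zeta_n\le2\Delta$. Chebyshev's inequality gives $1-p_n\le C\Delta$. Define
$$Z_0=0,\qquad Z_n=\frac{Z_{n-1}+\zeta_n}{p_n},\qquad L_n[x]=16\big(\ell_n+\mathbf 1\{|U_n|\le1\}Z_n\big).$$
When $x$ is $i$'s actual path, $L_n[x]$ is a martingale that starts at one. Let $L[x]$ be its terminal value, so $\mathbb EL[x]=1$. At the end of the slot, $0\le Z\le C\tau$, and either $\ell=0$ or $\tau\ge1$. Therefore $0\le L[x]\le C\tau K$.

Let $L_a$ be the terminal value computed from the realized signals and the constant path $a$. It obeys the same bounds. Under $N(z\Delta,\Delta)$, the mean of $\ell_n$ and the probability that $|U_n|\le1$ are both $C\Delta$-Lipschitz in $z\in[-2,2]$. Since $\tanh$ is Lipschitz,
$$|\zeta_n[x]-\zeta_n[a]|+|p_n[x]-p_n[a]|\le C\Delta\big(|x_n-a|+|S_{n-1}-a(n-1)\Delta|\big).$$
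Now $\Delta\sum_n|x_n-a|=\tau-aS$, and $Z=\sum_n\zeta_n/\prod_{k\ge n}p_k$. It follows that $|L[x]-L_a|\le CK(\tau-aS)$. By (a),
$$\Big|\sum_aw_aL_a-L[x]\Big|\le C\,\frac{\tau^2-S^2}{\tau}\le Cd .$$
Taking expectations proves (b).

(c) Let $\tilde u_n$ be $u_n$ clipped to $[-1,1]$. Its conditional mean is at most $2\Delta$ in absolute value, and its derivative in $x_n$ lies in $[\Delta/2,\Delta]$. So there are bounded coefficients $k_b,k_b'$ for which $k_b\Delta+k_b'\tilde u_n$ has conditional mean $G_n$ at both $x_n=1$ and $x_n=-1$. At other actions the error is at most $C\Delta(1-|x_n|)$. Set
$$\hat G=\sum_n\delta^{n-1}(k_b\Delta+k_b'\tilde u_n).$$
Only the last signal of a slot can be clipped, so the partial sums of the $\tilde u_n$ are at most $5/4$ in absolute value. Summation by parts gives $|\hat G|\le C$.

(d) The event $K=0$ requires a single signal with $|u_n|>3/4$. Its conditional probability tends to zero with $\Delta$, uniformly. Up to time $1/256$, the drift moves $U$ by less than $1/8$. By Kolmogorov's inequality, the noise reaches $1/8$ by then with probability at most $1/4$. So $\tau\ge1/256$ with probability at least $3/4$. ∎

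**The score.** Let $n_k$ be the number of periods in the phase before round $k$. For a word $\mathbf a\in\{-1,1\}^J$, let $\operatorname{maj}(\mathbf a)$ be its majority sign. Let $m(\mathbf a)\in\mathcal M_i$ be the level with the nearest codeword, with a fixed rule for ties.

If there is no audit, set
$$\delta^N\Psi=\Omega F/(1-\lambda).$$
Products with $\Omega$ are read as zero after an overshoot.

If the phase ends after round $k$, index the slots of that round by $l$, and let $\nu_l$ be the number of periods in the phase before slot $l$. For constants $\Lambda_1,\Lambda_2$ chosen below, let $\delta^N\Psi$ be the sum of four terms:
$$
\begin{aligned}
\mathrm{(I)}&=-2\sum_l\delta^{\nu_l}\hat G_l,\\
\mathrm{(II)}&=\mathbf 1\{k=1,\ i\text{ spoke}\}\,\frac{4\Omega}{\lambda}\sum_{\mathbf a}R_{m(\mathbf a)}\prod_l\chi_{l,a_l}L_{l,a_l},\\
\mathrm{(III)}&=-\mathbf 1\{k\ge2,\ i\text{ spoke}\}\,\Lambda_1H\delta^{n_{k-1}}\,\Theta_*\tau_*\sum_{\mathbf a}\chi_{*,-\operatorname{maj}(\mathbf a)}\prod_l\chi_{l,a_l}\tau_l,\\
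\mathrm{(IV)}&=\xi\Lambda_2H\,\delta^{-n_1}\big(2\delta^{n_k}-\delta^N\big).
\end{aligned}
$$
Here "spoke" refers to round $k$, and the subscript $*$ denotes the named slot of round $k-1$. For any slot, $\Theta$ indicates that $j$'s sign in it was a fresh coin.

Term (I) offsets profits in the audit, and (II) pays the correction from Lemma 2. Term (III) enforces constant signs and true reports. Term (IV) gives the score the required sign. Only the last two rounds enter, so the score stays bounded however long the audit lasts.

Let $d^k$ be the sum of $d$ over the slots of round $k$, and define
$$\mathcal E=\mathbb E\sum_{k\text{ played}}\delta^{n_k}Hd^k .$$
This is finite because the number of rounds is geometric. Under obedience, $\mathcal E=0$ and $D=0$. We evaluate the four terms in turn.

*Term (I).* Each round is the last with probability $1/2$, independently of play. By Lemma 3(c) and $H\ge1$,
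$$\mathbb E\Big[\sum_{n=n_1+1}^N\delta^{n-1}G_n+\mathrm{(I)}\Big]\le C\mathcal E. \tag{12}$$
The left-hand side is zero under obedience.

*Term (II).* Fix a production history $h$ without overshoot. The term is paid with probability $\lambda/4$. When $i$ speaks, round 1 is independent of $(\theta,H)$ given $h$. Moreover, $j$'s signs in that round are independent given the public history. Hence
$$\mathbb E[\mathrm{(II)}\mid h]=\Omega\sum_m\pi_m\,\mathbb E[R_m\mid h],\qquad\pi_m=\mathbb E\Big[\sum_{\mathbf a:\,m(\mathbf a)=m}\prod_lw_{l,a_l}L_{l,a_l}\ \Big|\ h,\ i\text{ speaks}\Big]\ge0 .$$
Let $\pi=\sum_m\pi_m$ and $\bar d=\mathbb E[d^1\mid h,\ i\text{ speaks}]$. Then $\pi$ is the mean of a product of $J$ factors $\sum_aw_{l,a}L_{l,a}\in[0,C]$. Removing the factors one at a time, starting from the last, Lemma 3(b) gives $|\pi-1|\le\mathrm{poly}\cdot\bar d$.

Let $R^*=\max_m\mathbb E[R_m\mid h]$. By Lemma 2,
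$$\mathbb E[\Phi+F\mid h]+\sum_m\pi_m\mathbb E[R_m\mid h]\le-\lambda D+(\pi-1)R^*,$$
and $|R^*|\le\mathrm{poly}\cdot\lambda\,\mathbb E[H\mid h]$. By (6), $\mathcal E\ge(\lambda/4)\,\mathbb E[H\bar d]$. Therefore
$$\mathbb E\big[\Omega(\Phi+F)+\mathrm{(II)}\big]\le-\lambda\,\mathbb E[\Omega D]+\mathrm{poly}\cdot\mathcal E. \tag{13}$$

Suppose $i$ is obedient with level $m$. By Lemma 3(a), only the word it actually plays can have positive weight, and only if all $K_l=1$. That word then decodes to $m$. So $\pi_m=\pi=1$, and the left-hand side of (13) is zero.

*Term (III).* Condition on the public history through round $k$ and on all of $j$'s private draws, except its fresh coins in round $k$ and in the named slot. Since $j$ does not speak in round $k$, each of these coins has affected only its own slot. They are therefore conditionally independent, and taking expectations replaces each $\chi$ by $w$.

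Under obedience the result is zero. Indeed, the only word that can have positive weight has majority equal to $i$'s sign $a_*$ in the named slot, and $w_{*,-a_*}=0$.

In general, Lemma 3(a) gives $\tau_*w_{*,a}\ge cK_*d_*$ for both signs $a$. Thus
$$\Theta_*\tau_*\sum_{\mathbf a}w_{*,-\operatorname{maj}(\mathbf a)}\prod_lw_{l,a_l}\tau_l\ \ge\ c\,\Theta_*K_*d_*\prod_l\tau_lK_l .$$
By Lemma 3(d), the last product has mean at least $c^J$, given everything before round $k$.

We next remove the factor $\Theta_*K_*$. We claim that every slot satisfies
$$\mathbb E[\Theta Kd]\ge\frac{e^{-6J}}{2J}\,\mathbb Ed, \tag{14}$$
conditional on everything determined before its round, including $H$.

The running value $n\Delta-|S_n|$ is nondecreasing, and its $n$th increment is determined before the $n$th signal. It thus suffices to show that, at any public history at which the slot is running, $\Theta K=1$ has conditional probability at least $e^{-6J}/(2J)$.

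If $j$ is not the speaker, or an earlier slot of the round ended with $|U|>1$, then $\Theta=1$. Otherwise, $\Theta=1$ when this slot is $j$'s private slot, which has prior probability $1/J$. The likelihood of $j$'s signs so far in the round is proportional to $\exp\sum_lb_l(U_l-S_l)$, and each $|U_l-S_l|\le3$. So the posterior probability is at least $e^{-6J}/J$. Lemma 3(d) supplies the remaining factor $1/2$, which proves (14).

Given any round and any of its slots, the probability is $1/(8J)$ that exactly one more round is played, that $i$ speaks in it, and that this slot is named. Summing over rounds and slots,
$$\mathbb E\,\mathrm{(III)}\le-\Lambda_1\,\mathcal E/\mathrm{poly}. \tag{15}$$

*Term (IV).* Let $\mathbf 1_k$ indicate that round $k$ is played. The coin that ends the audit is fair and independent of play. Hence, given production and $H$,
$$\mathbb E\big[\mathbf 1\{k\text{ is last}\}(2\delta^{n_k}-\delta^N)\big]=\mathbb E[\mathbf 1_k\delta^{n_k}]-\mathbb E[\mathbf 1_{k+1}\delta^{n_{k+1}}].$$
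The sum over $k$ telescopes to $\lambda\delta^{n_1}$. So every strategy gives
$$\mathbb E\,\mathrm{(IV)}=\xi\lambda\Lambda_2\,\mathbb EH. \tag{16}$$

**Choice of constants.** All bounds so far are uniform in $c_0\in[-1,1]$.

First choose $\Lambda_1\le\mathrm{poly}$ so that (15) outweighs the multiples of $\mathcal E$ in (12) and (13).

Next, (6) and Lemmas 2 and 3 give
$$\delta^{-N}\big|\mathrm{(I)}+\mathrm{(II)}+\mathrm{(III)}\big|\le\mathrm{poly}\cdot H,\qquad\Lambda_2H\le\xi\,\delta^{-N}\mathrm{(IV)}\le6\Lambda_2H .$$
Choose $\Lambda_2\le\mathrm{poly}$ so that $\xi\Psi\ge0$ after every audit. Without an audit, $\xi\Psi\ge0$ by Lemma 2. In all cases $|\Psi|\le M:=\mathrm{poly}/\lambda$, which depends on neither $r$ nor $\Delta$.

Finally, set $c_0=\xi\lambda\Lambda_2\mathbb EH$. By (8), $|c_0|\le\lambda\cdot\mathrm{poly}\le1$ for large $T$, as required.

The payment made without an audit has mean $\mathbb E[\Omega F]$. By (16), the left-hand side of (5) therefore equals
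$$\Big(c_0+\mathbb E\sum_{n\le n_1}\delta^{n-1}G_n+\mathbb E[\Omega F]+\mathbb E\,\mathrm{(II)}\Big)+\mathbb E\Big[\sum_{n=n_1+1}^N\delta^{n-1}G_n+\mathrm{(I)}\Big]+\mathbb E\,\mathrm{(III)} .$$
By Lemma 1 and (13), the first part is at most $\mathrm{poly}\cdot\mathcal E$. By (12), (15), and the choice of $\Lambda_1$, the sum is at most zero. Under obedience each of the three parts is zero. ∎
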